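# Euler's discordant forms and Legendre curves of rank zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $m$ be a nonzero integer. We prove that the elliptic curve $Y^2=X(X+m)(X+n)$ has rank zero for infinitely many positive integers $n$, and that $n$ and $n-m$ can be taken to be fixed multiples of primes. For the Legendre family $m=1$, Caro and Pasten had obtained infinitely many integers $n$ of rank zero assuming that there are infinitely many Mersenne primes. We then show that the rank is zero for a positive proportion of all positive integers $n$. Consequently, Euler's forms $x^2+my^2$ and $x^2+ny^2$ are discordant for a set of $n$ of positive lower density.

2020 *Mathematics Subject Classification.* Primary 11G05; Secondary 11D09, 11N36, 11A15.

## 1. Introduction

Let $m$ and $n$ be distinct nonzero integers. The forms $x^2+my^2$ and $x^2+ny^2$ are *concordant* if both are nonzero squares for some positive integers $x,y$, and *discordant* otherwise. Euler asked which pairs are concordant; see K. Ono [O]. We fix $m$ and let $n$ vary. A solution of Euler's problem gives a rational point with $X=x^2/y^2$ and $Y\ne0$ on the elliptic curve
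$$E_n:\quad Y^2=X(X+m)(X+n).$$
For $m=1$ these curves form the Legendre family, which has generic rank zero.

By Silverman's specialization theorem, all but finitely many fibres of a non-isotrivial elliptic surface over $\mathbb Q$ have rank at least the generic rank. It is conjectured that equality holds infinitely often. For the Legendre family, J. Caro and H. Pasten [CP] obtained the following conditional result.

**Theorem 1.1** (Caro–Pasten). *If there are infinitely many Mersenne primes, then $Y^2=X(X+1)(X+n)$ has rank zero for infinitely many positive integers $n$.*

M. Melistas [Me] used almost primes to bound the rank of infinitely many fibres in various families. The first unconditional case of the conjecture is due to D. Zywina [Z1].

**Theorem 1.2** (Zywina). *The curve $Y^2=X(X^2-X+t)$ has rank zero for infinitely many rational numbers $t$.*

This theorem, like the related work in [KP] and [Z2], combines descent with prime values of polynomials in at least two variables. Both the numerator and the denominator of $t$ must move. For integer parameters only one variable is available, and the same approach leads to a problem of twin prime type. As far as we know, no non-isotrivial surface has been shown unconditionally to have infinitely many *integral* fibres of generic rank.

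Put
$$s(n)=\dim_{\mathbb F_2}\operatorname{Sel}_2(E_n/\mathbb Q)-2,$$
so that $\operatorname{rank}E_n(\mathbb Q)\le s(n)$. Our first theorem removes the hypothesis from Theorem 1.1 and treats every $m$.

**Theorem 1.3.** *Let $m$ be a nonzero integer and let $r\in\{0,1\}$. There are positive integers $a,a'$ for which infinitely many positive integers $n$ satisfy*
$$s(n)=r,\qquad n=aP,\qquad n-m=a'Q$$
*with $P$ and $Q$ prime. In particular, $E_n$ has rank zero for infinitely many positive integers $n$.*

*Example* 1.4. Let $m=1$. The value $n=7$ gives concordant forms, since $3^2+4^2=5^2$ and $3^2+7\cdot4^2=11^2$. The value $n=2$ gives discordant forms, since $E_2$ is isomorphic to Fermat's curve $Y^2=X^3-X$.

Silverman's density conjecture and the expected variation of the root number suggest that a positive proportion of the fibres of a non-isotrivial surface have generic rank; see [CP, Section 4]. We prove this for the integral fibres of our families.

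**Theorem 1.5.** *Let $m$ be a nonzero integer and let $r\in\{0,1\}$. There is a constant $c_m>0$ such that*
$$\#\{1\le n\le x:\ n\ne m,\ s(n)=r\}\ge c_mx$$
*for all sufficiently large $x$.*

**Corollary 1.6.** *For each nonzero integer $m$, the positive integers $n$ with*
$$E_n(\mathbb Q)=\{O,\,(0,0),\,(-m,0),\,(-n,0)\}$$
*have positive lower density. For all these $n$, the forms $x^2+my^2$ and $x^2+ny^2$ are discordant.*

*Remark* 1.7. If $s(n)=1$, then the $2^\infty$-Selmer group of $E_n$ has corank one. According to the recent preprint [Op], this forces rank one. Granting that result, Theorem 1.5 also gives a positive proportion of concordant pairs. None of our proofs uses [Op].

Section 2 contains the proof of Theorem 1.3. We use the sets of D. R. Heath-Brown [H1] in which the difference of any two members divides both. These were combined with the Maynard–Tao theorem in [BPP]. As we cannot tell which two linear forms will take prime values, we prescribe Legendre symbols for all pairs in advance, and reserve a prime for each pair to correct a sign. H. Pan and Z.-W. Sun [PS] used this technique for consecutive primes.

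Theorem 1.5 is proved in Section 3. There the Maynard–Tao theorem is replaced by a density argument of the kind used by A. Hildebrand [Hi] for consecutive integers with large prime factors. Treating Legendre symbols as random entries of a descent matrix is familiar from quadratic twist families; see [Sw] and [Sm].

The letters $p,q,\ell$ denote primes, $\lambda$ is the Liouville function, and $\omega(d)$ is the number of distinct prime factors of $d$. For an odd prime $p\nmid a$ we define $[a/p]\in\mathbb F_2$ by $(\frac ap)=(-1)^{[a/p]}$.

The substitution $X\mapsto X-m$ replaces $(m,n)$ by $(-m,n-m)$. Since $m$ and $-m$ are not both squares, we may assume in proving both theorems that **$-m$ is not a square**.

## 2. Proof of Theorem 1.3

A finite set of linear polynomials in $\mathbb Z[t]$ is *admissible* if no prime divides all the values of their product. The next result can be found in [M] and [G, Theorem 6.4].

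**Lemma 2.1** (Maynard–Tao). *There is an integer $k_0\ge2$ with the following property. For any admissible set of $k_0$ distinct linear polynomials with positive integer coefficients, there are infinitely many positive integers at which at least two of the polynomials are prime.*

We recall the standard facts on complete $2$-descent [Si, Chapter X]. For a place $v$ of $\mathbb Q$, let $G_v=\mathbb Q_v^\times/\mathbb Q_v^{\times2}$. The map $(X,Y)\mapsto(X,X+m)$, defined for $Y\ne0$, extends to a homomorphism $E_n(\mathbb Q_v)\to G_v^2$ with kernel $2E_n(\mathbb Q_v)$. Denote its image by $K_v(n)$. The kernel is infinite, so every element of $K_v(n)$ comes from a point with $Y\ne0$.

The index of $K_v(n)$ in $G_v^2$ is $2$ for $v=\infty$, is $8$ for $v=2$, and is $4$ otherwise. If $p\nmid 2mn(n-m)$, then $K_p(n)$ consists of the pairs with even valuations. The group $\operatorname{Sel}_2(E_n/\mathbb Q)$ consists of the pairs $(\alpha,\beta)\in(\mathbb Q^\times/\mathbb Q^{\times2})^2$ that lie in $K_v(n)$ for every $v$.

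Let $\varepsilon_p(n)$ be the local root number of $E_n$ at $p$. It equals $1$ for good or nonsplit multiplicative reduction, and $-1$ for split multiplicative reduction. Monsky's parity theorem [Mo] states that
$$(-1)^{s(n)}=-\prod_p\varepsilon_p(n).\tag{2.1}$$

**Lemma 2.2.** (i) *Both $K_v(n)$ and $\varepsilon_p(n)$ are locally constant functions of $n\ne0,m$ in the relevant local field.*

(ii) *Suppose that $p\nmid2m$ and $p\mid n$. Then $\varepsilon_p(n)=-(\frac mp)$. If $p\,\|\,n$, then every $(\alpha,\beta)\in K_p(n)$ satisfies $\beta=m^{\operatorname{ord}_p\alpha}$ in $G_p$.*

(iii) *Suppose that $q\nmid2m$ and $q\mid n-m$. Then $\varepsilon_q(n)=-(\frac{-m}q)$. If $q\,\|\,n-m$, then every $(\alpha,\beta)\in K_q(n)$ satisfies $\alpha=(-m)^{\operatorname{ord}_q\beta}$ in $G_q$.*

*Proof.* For root numbers, (i) is [DD, Proposition 3.3]. If $X(X+m)(X+n)$ is a nonzero square in $\mathbb Q_v$, it remains so when $n$ is replaced by a nearby $n'$. Hence $K_v(n)\subseteq K_v(n')$ for $n'$ close to $n$. These groups have the same order, so they are equal.

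In (ii) the reduction is $Y^2=X^2(X+m)$, which is split exactly when $(\frac mp)=1$. Now let $p\,\|\,n$ and take a point with $Y\ne0$. If $\operatorname{ord}_pX\le0$, then $X(X+n)$ is a square. Thus $X+m$ is a square and $\operatorname{ord}_pX$ is even. If $\operatorname{ord}_pX>0$, then $X+m=m$ in $G_p$. In this case the valuations of $X$ and $X+n$ have even sum and minimum $1$, so both are odd.

Part (iii) follows from (ii) by the substitution $X\mapsto X-m$. ∎

**Lemma 2.3.** *Let $k\ge2$ and $r\in\{0,1\}$. There are positive integers $b_1<\dots<b_k$, with $b_j-b_i\mid b_i$ whenever $i<j$, for which the following holds. Let $S$ consist of $\infty$ and the primes dividing $k!\,m\,b_1\cdots b_k$. For $i<j$ put*
$$n_{ij}=n_{ij}(t)=\frac{b_j}{b_j-b_i}(b_it+m),\quad\text{so that}\quad n_{ij}-m=\frac{b_i}{b_j-b_i}(b_jt+m).\tag{2.2}$$
*Then there are an integer $t_0$ and positive integers $R,d_1,\dots,d_k$ composed of primes in $S$, with $R$ divisible by $8$, by every prime in $S$ and by every $d_i$, such that for all large $t\equiv t_0\pmod R$:*

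(i) *The numbers $T_i=(b_it+m)/d_i$ are pairwise coprime positive integers with no prime factor in $S$.*

(ii) *For $v\in S$, the group $K_v(n_{ij})$ and the classes of $n_{ij}$ and $n_{ij}-m$ in $G_v$ do not depend on $t$.*

(iii) *If $T_i$ and $T_j$ are squarefree and $\lambda(b_it+m)=\lambda(b_jt+m)$, then $s(n_{ij})\equiv r\pmod2$.*

*Proof.* If $b_1<\dots<b_k$ have the divisibility property and $L=b_1\cdots b_k$, then so do $L,L+b_1,\dots,L+b_k$. Such sets therefore exist for every $k$, as in [H1].

Let $\Delta=\prod_{i<j}(b_j-b_i)$. Adding the same positive multiple of $\Delta$ to every $b_i$ preserves the property. Choose distinct primes $\ell_{ij}>\Delta$, one for each pair $i<j$, with $\ell_{ij}\equiv1\pmod{4m}$. By the Chinese Remainder Theorem we may arrange that $\ell_{ij}\mid b_j$ for all pairs. Then $\ell_{ij}$ divides no other member of the set. Note also that a common prime factor of $b_it+m$ and $b_jt+m$ divides $m\Delta$, and so lies in $S$.

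Let $\mathcal F$ be a set of pairs $i<j$, to be chosen below. If $p=\ell_{ij}$ with $(i,j)\in\mathcal F$, choose an integer $t_p$ with $p\,\|\,b_it_p+m$. For every other prime $p\in S$ put $t_p=0$. In all cases $n_{ij}(t_p)\ne0,m$ for every pair.

Let $R$ be a sufficiently high power of the product of the primes in $S$. Choose $t_0$ congruent to $t_p$ modulo the $p$-part of $R$ for each $p\in S$. Then (i) holds with
$$d_i=|m|\prod_{j:\,(i,j)\in\mathcal F}\ell_{ij},$$
and (ii) follows from Lemma 2.2(i). Moreover $\varepsilon_p(n_{ij}(t))=\varepsilon_p(n_{ij}(t_p))$ for $p\in S$.

Each $T_i$ is congruent to $m/|m|$ modulo $4m$. Hence the product of Jacobi symbols $\kappa=(\frac m{T_i})(\frac{-m}{T_j})$ depends only on $m$. If $T_i$ and $T_j$ are squarefree, then (2.1) and Lemma 2.2 give
$$(-1)^{s(n_{ij})}=\sigma_{ij}\,\lambda(b_it+m)\lambda(b_jt+m),\qquad \sigma_{ij}=-\kappa\,\lambda(d_id_j)\prod_{p\in S}\varepsilon_p(n_{ij}(t_p)).$$

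Consider the effect of adding a new pair $(i',j')$ to $\mathcal F$, and write $\ell=\ell_{i'j'}$. The factor $\lambda(d_id_j)$ changes sign exactly when $i'\in\{i,j\}$. Among the local root numbers, only the one at $\ell$ can change.

Since $m$ and $-m$ are squares modulo $\ell$, that root number is $-1$ exactly when $\ell\mid n_{ij}(n_{ij}-m)$. By (2.2), before the addition this happens exactly when $j'\in\{i,j\}$. Afterwards it happens exactly when $\{i',j'\}$ meets $\{i,j\}$. So the root number changes exactly when $i'\in\{i,j\}$ and $j'\notin\{i,j\}$.

Thus $\sigma_{i'j'}$ changes sign and no other $\sigma_{ij}$ does. We can therefore choose $\mathcal F$ so that $\sigma_{ij}=(-1)^r$ for all $i<j$. This proves (iii). ∎

Keep this notation, fix a pair $i<j$, and write $n=n_{ij}$. Let $U$ be the subgroup of $\mathbb Q^\times/\mathbb Q^{\times2}$ generated by $-1$ and the primes in $S$. It has order $2^{|S|}$.

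Take two lists $p_1,\dots,p_u$ and $q_1,\dots,q_{u'}$ of primes outside $S$, and an arbitrary $u\times u'$ matrix $A$ over $\mathbb F_2$. For
$$\alpha_0,\beta_0\in U,\qquad e,f\in\mathbb F_2,\qquad \xi\in\mathbb F_2^u,\qquad\zeta\in\mathbb F_2^{u'},$$
put
$$\alpha=\alpha_0n^e\prod_\mu p_\mu^{\xi_\mu},\qquad\beta=\beta_0(n-m)^f\prod_\nu q_\nu^{\zeta_\nu}.\tag{2.3}$$
Consider the following homogeneous linear system in $(\alpha_0,\beta_0,e,f,\xi,\zeta)$:
$$(\alpha,\beta)\in K_v(n)\qquad(v\in S),\tag{2.4}$$
$$(A\zeta)_\mu=\big[\beta_0(-m)^fm^{e+\xi_\mu}/p_\mu\big]\qquad(1\le\mu\le u),\tag{2.5}$$
$$(A^{\mathsf T}\xi)_\nu=\big[\alpha_0m^e(-m)^{f+\zeta_\nu}/q_\nu\big]+[-1/q_\nu]\sum_\mu\xi_\mu[-1/p_\mu]\qquad(1\le\nu\le u').\tag{2.6}$$
By Lemma 2.3(ii), this system does not depend on $t$. It depends on the two lists only through their residues modulo $R$. We call $A$ *good* if the system has at most $8$ solutions.

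Let $D=2|S|+3$, and let $u'_+$ be the number of $\nu$ with $(\frac{-m}{q_\nu})=1$. We call the ordered pair of lists *balanced* if each list meets every reduced class modulo $R$ and
$$u'_++D\le u\le u'-D.$$
This condition also depends only on the residues modulo $R$.

**Lemma 2.4.** (i) *Suppose that $T_i=Pp_1\cdots p_u$ and $T_j=Qq_1\cdots q_{u'}$ are squarefree, with $P$ and $Q$ prime. If the matrix with entries $A_{\mu\nu}=[q_\nu/p_\mu]$ is good, then $s(n)\le1$.*

(ii) *For a balanced pair of lists, at least a quarter of all $u\times u'$ matrices are good.*

*Proof.* (i) Let $(\alpha,\beta)$ lie in the Selmer group. By Lemma 2.2, a prime outside $S$ at which $\alpha$ has odd valuation divides $T_i$. Likewise, one at which $\beta$ has odd valuation divides $T_j$. Hence $(\alpha,\beta)$ has a unique expression (2.3), and (2.4) holds.

We have $n-m\equiv-m\pmod{p_\mu}$, so Lemma 2.2(ii) gives (2.5). We also have $n\equiv m\pmod{q_\nu}$, so Lemma 2.2(iii) and quadratic reciprocity give (2.6). Thus the Selmer group has at most $8$ elements.

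(ii) Choose $A$ uniformly at random. We divide the solutions into four classes.

*Case 1: $\xi=0$ and $\zeta=0$.* An element of $U$ that is a quadratic residue modulo primes in every reduced class modulo $R$ is trivial. Hence (2.5) and (2.6) determine $\beta_0$ and $\alpha_0$ from $e$ and $f$. There are at most $4$ such solutions.

*Case 2: $\xi\ne0$ and $\zeta=0$.* There are at most $2^{2|S|+2+u}$ candidates. Each satisfies (2.6) with probability $2^{-u'}$. The expected number of solutions is at most $1/2$.

*Case 3: $\xi=0$ and $\zeta\ne0$.* Whenever $(\frac{-m}{q_\nu})=-1$, equation (2.6) determines $\zeta_\nu$ from $\alpha_0,e,f$, independently of $A$. This leaves at most $2^{2|S|+2+u'_+}$ candidates. Each satisfies (2.5) with probability $2^{-u}$. The expected number is again at most $1/2$.

*Case 4: $\xi\ne0$ and $\zeta\ne0$.* The map from all tuples $(\alpha_0,\beta_0,e,f,\xi,\zeta)$ to $\prod_{v\in S}G_v^2$ given by (2.3) is surjective. Indeed, $\alpha_0$ and $\beta_0$ can produce any signs and valuations, after which one prime from each list can produce any unit classes.

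The subgroup $\prod_{v\in S}K_v(n)$ has index $4^{|S|}$. Therefore exactly $2^{u+u'+2}$ tuples satisfy (2.4). For nonzero $\xi$ and $\zeta$, the linear map $A\mapsto(A\zeta,A^{\mathsf T}\xi)$ has rank $u+u'-1$, since after a change of bases it reads off one column and one row. So (2.5) and (2.6) hold together with probability at most $2^{1-u-u'}$. The expected number of solutions is at most $8$.

Altogether, the expected number of solutions with $(\xi,\zeta)\ne(0,0)$ is at most $9$. If $A$ is not good, there are at least $16$ solutions, and at least $12$ of them have $(\xi,\zeta)\ne(0,0)$. By Markov's inequality this has probability at most $3/4$. ∎

*Proof of Theorem 1.3.* Apply Lemma 2.3 with $k=k_0$. Since $-m$ is not a square, exactly half of the reduced classes modulo $R$ consist of integers $c$ whose positive representatives satisfy $(\frac{-m}c)=-1$.

For each $i$, form a list of residues consisting of every reduced class once, followed by $g_i$ copies of one class with $(\frac{-m}c)=-1$. Choose the numbers $g_i$ so that
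$$g_1\ge D,\qquad g_{i+1}\ge g_i+D,\qquad(-1)^{g_i}=\lambda(d_i).$$
For $i<j$, the $i$-th and $j$-th lists form a balanced pair. By Lemma 2.4(ii) we can select a good matrix $A^{ij}$ for each such pair.

We now choose distinct primes $p_{i,\mu}\notin S$, with $p_{i,\mu}$ in the $\mu$-th class of the $i$-th list, such that
$$[p_{j,\nu}/p_{i,\mu}]=A^{ij}_{\mu\nu}\qquad\text{whenever }i<j.$$
If the lists are treated in increasing order, each new prime need only lie in a suitable reduced class modulo $R$ times a product of earlier primes. Dirichlet's theorem provides it.

Put $M=R\prod_{i,\mu}p_{i,\mu}^2$. Choose a large $t_1\equiv t_0\pmod R$ with $p_{i,\mu}\,\|\,b_it_1+m$ for all $i$ and $\mu$. The polynomials
$$L_i(\tau)=\frac{b_i(t_1+M\tau)+m}{d_i\prod_\mu p_{i,\mu}}\qquad(1\le i\le k)$$
have positive integer coefficients and distinct roots. No prime factor of $M$ divides any of their values. Any other prime exceeds $k$ and divides none of the leading coefficients. Hence these polynomials form an admissible set.

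By Lemma 2.1, there is a pair $i<j$ such that $P=L_i(\tau)$ and $Q=L_j(\tau)$ are both prime for infinitely many $\tau$. Take such a $\tau$ large, and put $t=t_1+M\tau$. Then $T_i$ and $T_j$ are squarefree, and Lemma 2.4(i) gives $s(n_{ij})\le1$.

Our choice of the parities of $g_i$ and $g_j$ ensures that $\lambda(b_it+m)=\lambda(b_jt+m)$. Therefore $s(n_{ij})=r$ by Lemma 2.3(iii). Finally, (2.2) shows that $n_{ij}/P$ and $(n_{ij}-m)/Q$ are positive integers independent of $\tau$. ∎

## 3. Proof of Theorem 1.5

We now let the auxiliary primes be the small prime factors of $T_i$ for a random $t$. To control their Legendre symbols we use the following estimate [H2, Lemma 4].

**Lemma 3.1** (Heath-Brown). *Let $M,N\ge1$ and $|\alpha_a|,|\beta_b|\le1$. Then*
$$\sum_{M<a\le2M}\ \sum_{N<b\le2N}\alpha_a\beta_b\Big(\frac ab\Big)\ll MN\min(M,N)^{-1/32},$$
*where $a$ and $b$ run over odd squarefree integers.*

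The parameters are chosen in the following order. First, $h$ is a large integer, to be fixed as an absolute constant. Put $B=400h^2$, and let $k\ge e^h$ be a multiple of $B$. Apply Lemma 2.3 with this $k$ and the given $r$. Next, $w$ is a power of $2$ that exceeds every prime in $S$ and is sufficiently large in terms of $h$ and $R$. Finally, $x$ is sufficiently large in terms of all these quantities.

Implied constants in this section are absolute unless a dependence is indicated, and $o(1)$ refers to $x\to\infty$.

Let $z$ be the largest power of $2$ not exceeding $x^{1/h}$, and put $W=R\prod_{p\le w,\ p\notin S}p$. Choose $t$ uniformly from the integers satisfying
$$x<t\le2x,\qquad t\equiv t_0\pmod R,\qquad t\equiv0\pmod{W/R}.$$
Then no $T_i$ has a prime factor up to $w$.

Let $\mathcal P_i$ be the set of prime factors of $T_i$ in $(w,z]$, listed in increasing order. Let $\mathbf c_i$ be the list of their residues modulo $R$. For $i<j$ put
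$$A^{ij}=\big([q/p]\big)_{p\in\mathcal P_i,\ q\in\mathcal P_j}.$$

We compare these data with an *ideal model*. In that model each prime $p\in(w,z]$ is placed in $\mathcal P_i$ with probability $1/p$, independently for all $p$ and $i$. The lists $\mathbf c_i$ are formed as before. Given the lists, all entries of all the matrices $A^{ij}$ are independent and uniform in $\mathbb F_2$.

The next lemma combines the Kubilius model with an equidistribution statement for Legendre symbols of the type proved by A. Smith [Sm, Section 6]. We give a direct proof of the version that we need.

**Lemma 3.2.** *Let $I\subseteq\{1,\dots,k\}$ have at most four elements. The joint distribution of the lists $\mathbf c_i$ and the matrices $A^{ij}$ with indices in $I$ is within total variation distance $O(e^{-h/4})$ of its distribution in the ideal model.*

*Proof.* We first treat the sets $\mathcal P_i$. For $p\in(w,z]$, the conditions $p\mid T_i$ with $i\in I$ define $|I|$ distinct classes for $t$ modulo $p$.

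Prescribe disjoint sets $\mathcal P_i$ for $i\in I$, and suppose that the product $a$ of all their members is at most $x^{1/4}$. Apply the fundamental lemma of the sieve [IK, Lemma 6.3], with level $x^{1/4}\ge z^{h/4}$, to the resulting progression modulo $Wa$. The number of $t$ producing exactly these sets is
$$\big(1+O(e^{-h/4})\big)\frac{x}{Wa}\prod_{\substack{w<p\le z\\p\nmid a}}\Big(1-\frac{|I|}p\Big)+O\Big(\sum_{d\le x^{1/4}}4^{\omega(d)}\Big).$$
There are at most $x^{1/4+o(1)}$ such prescriptions, so the last error terms sum to $o(x/W)$.

The main terms correspond to assigning each $p$ independently to at most one index, with probability $1/p$ for each index. Under that distribution, Markov's inequality applied to $a^{1/\log z}$ gives
$$\Pr(a>x^{1/4})\le e^{-h/4}\prod_{p\le z}\Big(1+\frac{4(p^{1/\log z}-1)}p\Big)\ll e^{-h/4}.$$
Allowing a prime to be assigned independently to several indices changes the distribution by $O(\sum_{p>w}p^{-2})$. Thus, at a total cost of $O(e^{-h/4})$, we may suppose that the sets $\mathcal P_i$ are distributed as in the ideal model.

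It remains to replace the Legendre symbols by independent bits. Reveal the selected primes in the intervals $(y,2y]$, for $y=w,2w,\dots,z/2$ in turn. The probability of two or more selections in $(y,2y]$ is $O((\log y)^{-2})$. We stop if this occurs.

If exactly one prime $p$ is selected, record its index $i$, its class $c$ modulo $R$, and the vector of symbols $[p'/p]$ for all previously selected primes $p'$. The probability that $(i,p)$ is the only selection in the interval is $\rho_y/(p-1)$, where $\rho_y\le1$ does not depend on $i$ or $p$. Put
$$\Theta_c(d)=\Bigg|\sum_{\substack{y<p\le2y\\p\equiv c\ (\mathrm{mod}\ R)}}\frac1{p-1}\Big(\frac dp\Big)\Bigg|\le1.$$

Condition on the earlier primes, and replace the recorded vector by a uniform vector. By Fourier inversion, this changes the distribution of the new record by at most $4\sum_c\sum_d\Theta_c(d)$, where $d>1$ runs over the divisors of the product of the earlier primes.

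A given $d$ is such a divisor with probability at most $4^{\omega(d)}/d$. From now on let $d>1$ run over the squarefree integers composed of primes in $(w,y]$. By the Cauchy–Schwarz inequality, the expected cost of this step is at most
$$4\sum_c\sum_d\frac{4^{\omega(d)}}d\Theta_c(d)\ll(\log y)^8\sum_c\Big(\sum_d\frac{\Theta_c(d)}d\Big)^{1/2}.\tag{3.1}$$

We claim that
$$\sum_d\frac{\Theta_c(d)}d\ll_R(\log y)^{-20}.\tag{3.2}$$
Since $d>1$ is squarefree and coprime to $R$, the product of $(\frac d\cdot)$ with any character modulo $R$ is nonprincipal. The Siegel–Walfisz theorem therefore handles the range $d\le(\log y)^{704}$.

The range $(\log y)^{704}<d\le\exp((\log y)^2)$ is covered by $O((\log y)^2)$ dyadic intervals. By Lemma 3.1, each contributes $O((\log y)^{-22})$. Finally, by Rankin's trick with exponent $1/\log y$, the larger $d$ contribute at most
$$\frac1y\prod_{p\le y}\Big(1+\frac3p\Big)\ll\frac{(\log y)^3}y.$$
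This proves (3.2), and so (3.1) is $O_R((\log y)^{-2})$.

Couple the true records with records having independent uniform bits, one interval at a time. Summing over $y$, the probability that we stop or that the records differ is $O_R(1/\log w)$. This is at most $e^{-h/4}$ when $w$ is large.

By quadratic reciprocity, each entry of each $A^{ij}$ is a recorded bit plus a function of the recorded indices and classes. Different entries use different bits. The lemma follows. ∎

Lemma 3.2 controls only four indices at a time, although $k$ is large. Accordingly, the argument below uses only moments of order at most four.

*Proof of Theorem 1.5.* Call an index $i$ *active* if $T_i$ is squarefree and $T_i/\prod_{p\in\mathcal P_i}p$ is prime.

For large $x$, the number $T_i$ has at most one prime factor in $(x^{1-1/(2h)},x^{1-1/(4h)}]$. If it has one, the cofactor is less than $z$. By Mertens' theorem this occurs with probability
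$$\log\frac{4h-1}{4h-2}+o(1)>\frac1{4h}.$$
The probability that $p^2\mid T_i$ for some $p\in(w,z]$ is at most $1/w+o(1)$. Hence each index is active with probability at least $1/(5h)$.

Split the active indices into two sets according to the value of $\lambda(b_it+m)$, and let $J=J(t)$ be a largest one. Then
$$\mathbb E|J|^2\ge(\mathbb E|J|)^2\ge\frac{k^2}{100h^2}=\frac{4k^2}B.\tag{3.3}$$

For $i<j$, let $H_{ij}$ be the indicator that $(\mathbf c_i,\mathbf c_j)$ is balanced, and let $V_{ij}$ be the indicator that $A^{ij}$ is good. Lemmas 2.3(iii) and 2.4(i) show that
$$i,j\in J\ \text{ and }\ V_{ij}=1\quad\Longrightarrow\quad s(n_{ij})=r.\tag{3.4}$$

We first show that $J$ contains many balanced pairs on average. Write $u_i=|\mathcal P_i|$. In the ideal model the $u_i$ are independent and identically distributed. Each is a sum of independent indicators whose total variance tends to infinity. Hence the largest probability of any single value is $o(1)$.

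Also in that model, Mertens' theorem for progressions and Chebyshev's inequality show that, with probability $1-o(1)$, every reduced class occurs $(1+o(1))\log\log x/\varphi(R)$ times in $\mathbf c_i$. Exactly half of the classes satisfy $(\frac{-m}c)=1$. So Lemma 3.2 gives, for the actual data and $i<j$,
$$\Pr(u_i<u_j\ \text{and}\ H_{ij}=0)\ll e^{-h/4}.\tag{3.5}$$

Let $\Phi$ be the distribution function of $u_i$ in the ideal model. Put
$$a_i=\lceil Bi/k\rceil,\qquad a_i^*=\lceil B\Phi(u_i)\rceil.$$
Both numbers lie in $\{1,\dots,B\}$. In the ideal model, $a_i^*$ takes each value with probability at most $1/B+o(1)$. Hence Lemma 3.2 gives
$$\Pr(a_i^*=a_j^*)\le\frac1B+O(e^{-h/4})\qquad(i\ne j).\tag{3.6}$$

The difference $a_i-a_i^*$ takes fewer than $2B$ values. Thus at least $|J|^2/(2B)$ ordered pairs $(i,j)\in J^2$ satisfy $a_i-a_i^*=a_j-a_j^*$. By (3.3), the expected number of these pairs is at least $2k^2/B^2$.

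Those with $a_i=a_j$ also have $a_i^*=a_j^*$. By (3.6), their expected number is at most $k+k^2/B^2+O(k^2e^{-h/4})$. Half of the remaining pairs have $i<j$. For these we have $a_i<a_j$, hence $a_i^*<a_j^*$, and hence $u_i<u_j$. Using (3.5) and $k\ge e^h$, we obtain
$$\mathbb E\sum_{\substack{i<j\\i,j\in J}}H_{ij}\ge\frac{k^2}{2B^2}-O(k^2e^{-h/4}).\tag{3.7}$$

Next we pass from balanced pairs to good matrices. The set $J$ might be correlated with the matrices, so we prove an estimate that is uniform over all sets of indices.

Let $\gamma_{ij}$ be the proportion of matrices that are good for the pair $i<j$ and the lists $\mathbf c_i,\mathbf c_j$. Lemma 2.4(ii) says that $\gamma_{ij}\ge H_{ij}/4$. Define a real $k\times k$ matrix $F$ by $F_{ij}=V_{ij}-\gamma_{ij}$ for $i<j$, and $F_{ij}=0$ otherwise. Its entries have absolute value at most $1$.

In the ideal model, given the lists, the entries of $F$ are independent and have mean zero. Therefore, by Lemma 3.2,
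$$\mathbb E\,F_{ij}F_{ij'}F_{i'j}F_{i'j'}\ll e^{-h/4}$$
whenever $i,i',j,j'$ are distinct. There are $O(k^3)$ quadruples with a repeated index. So the operator norm of $F$ satisfies
$$\mathbb E\|F\|^4\le\mathbb E\operatorname{tr}\big((FF^{\mathsf T})^2\big)\ll k^4e^{-h/4}.$$
For every set $J$ of indices we have $|\sum_{i,j\in J}F_{ij}|\le k\|F\|$. Combining this with (3.7) and Hölder's inequality, we find that
$$\mathbb E\sum_{\substack{i<j\\i,j\in J}}V_{ij}\ge k^2\Big(\frac1{8B^2}-O(e^{-h/16})\Big).$$

The implied constant is absolute and $B=400h^2$. We may therefore fix $h$ so that the right side is at least $k^2/(16B^2)$. For every large $x$, some pair $i<j$ then satisfies the hypothesis of (3.4) with probability at least $1/(16B^2)$.

There are $x/W+O(1)$ possible values of $t$, and $W$ does not depend on $x$. By (2.2), they give distinct positive integers $n_{ij}(t)\le3b_k^2x$. Hence $\gg_m x$ positive integers $n\le3b_k^2x$ have $s(n)=r$. This holds for all large $x$, which proves the theorem. ∎

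*Proof of Corollary 1.6.* If $s(n)=0$, then $E_n(\mathbb Q)$ is finite. By Mazur's theorem [Si, Theorem VIII.7.5], it either equals $E_n[2]$ or contains a point of order $3$ or $4$.

Under the descent map, the points of order $2$ have images
$$(mn,\,m),\qquad(-m,\,m(m-n)),\qquad(-n,\,m-n).$$
A point of order $4$ makes one of these images trivial. This happens for only $O_m(\sqrt x)$ positive integers $n\le x$.

A rational point of order $3$ has $X\in\mathbb Z$ by the Nagell–Lutz theorem, and satisfies
$$3X^4+4(m+n)X^3+6mnX^2-m^2n^2=0.$$
As a quadratic equation in $n$, this has discriminant $16X^3(X+m)^3$. So $X(X+m)$ must be a square. This leaves finitely many $X$, and hence finitely many $n$.

Theorem 1.5 with $r=0$ now gives the first assertion. The second follows because concordant forms yield a rational point with $Y\ne0$. ∎
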